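\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sE}{\mathsf{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sG}{\mathscr{G}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Itheorem}{Informal Theorem}
\newtheorem*{OP}{Open Problem}
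\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf Sharpness of the Phase Transition for Stochastic Reaction-Diffusion Equations on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study non-negative solutions of
\[
\partial_t\psi=\partial_x^2\psi+a\psi+V(\psi)+\lambda\psi\dot W\qquad\text{on }(0,\infty)\times\R,
\]
where $\dot W$ is space-time white noise. The reaction $V$ vanishes at zero and is dissipative at infinity, but its shape is otherwise arbitrary. In particular it can be bistable, as in the model of spatiotemporal intermittency of Zimmermann, Toral, Piro and San Miguel, whose transition is not detected by the linearized equation.

We prove that the transition is sharp at every noise level. There is a continuous curve $a_c(\lambda)$ such that: (i) if $a<a_c$, then all solutions die out exponentially fast, uniformly in the initial data; and (ii) if $a>a_c$, then there is a non-trivial invariant measure, whose density is at least a power of $a-a_c$. The proof replaces the exploration algorithms of percolation theory by a Girsanov drift that is adapted to the reversed flow of time.

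\medskip\noindent{\it Keywords:} Stochastic partial differential equations; invariant measures; sharp phase transition; bistability.

\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 35R60, 60K35.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\dot W$ be a space-time white noise on $\R\times\R$. This paper is about the long-run behavior of non-negative solutions to the It\^o equation
\begin{equation}\label{RD}
\partial_t\psi(t,x)=\partial_x^2\psi(t,x)+a\psi(t,x)+V(\psi(t,x))+\lambda\psi(t,x)\dot W(t,x),\qquad t>0,\ x\in\R,
\end{equation}
where $\lambda>0$, $a\in\R$ and $V(0)=0$. The conditions on $V$ are listed in \S2. They allow every polynomial of degree at least two with a negative leading coefficient. The example to keep in mind is the bistable cubic
\begin{equation}\label{cubic}
V(u)=u(u-\vartheta)(1-u),\qquad 0<\vartheta<1.
\end{equation}

Zimmermann, Toral, Piro and San Miguel \cite{ZTPS} proposed an equation of this kind, with a bistable reaction, as a model of spatiotemporal intermittency. Their simulations show a curve in parameter space that separates an absorbing phase from an active one. Khoshnevisan, Kim, Mueller and Shiu \cite{KKMS} proved that two such phases exist on the circle, for reactions that make zero unstable and for general noise coefficients. They treat small and large $\lambda$, and ask what happens in between. F\"oldes and Stacy \cite{FS} have since given a persistence criterion on bounded domains in terms of the Lyapunov exponent of the linearized equation. On the line, exponential mixing is known under sufficient dissipation \cite{SZZ}, and Mueller and Tribe \cite{MT} found a phase transition for a logistic equation with branching noise.

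These results do not cover the bistable model. There zero is linearly stable at every noise level, and the active phase is sustained by fronts that invade the empty regions. Physicists expect this transition to resemble that of directed percolation \cite{MP}, and no formula for its location is known. We show that it is nevertheless sharp.

\begin{Itheorem}\itshape
Whatever the shape of $V$, there is a continuous curve $\lambda\mapsto a_c(\lambda)$ with the following properties.
\begin{enumerate}
\item {\rm[Absorbing phase]} If $a<a_c(\lambda)$, then every solution of \eqref{RD} dies out exponentially fast.
\item {\rm[Active phase]} If $a>a_c(\lambda)$, then \eqref{RD} has infinitely many invariant measures, and the largest of them has density at least a power of $a-a_c(\lambda)$.
\item {\rm[Noise-induced transition]} If the positive state invades zero in the noiseless equation, then \eqref{RD} is in the active phase for small $\lambda$ and in the absorbing phase for large $\lambda$.
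\end{enumerate}
\end{Itheorem}

The main point is that items 1 and 2 have the same threshold. If the density tends to zero, however slowly, then any decrease of $a$ makes it tend to zero exponentially fast. We do not determine whether there is a non-trivial invariant measure on the critical curve itself.

Sharpness was proved for percolation by Menshikov \cite{Men} and Aizenman and Barsky \cite{AB}, and for the contact process by Bezuidenhout and Grimmett \cite{BG}. These arguments use additivity, which fails for a bistable reaction. Duminil-Copin, Raoufi and Tassion \cite{DRT} introduced a more flexible method based on the OSSS inequality \cite{OSSS}. It has been applied to smooth Gaussian fields \cite{MV}, and to monotone lattice systems with an absorbing state by Hartarsky \cite{Har} and by B\'erard, Dembin and Mar\^ech\'e \cite{BDM}. The last two papers are the closest to ours. In those lattice models the randomness in an empty region has no effect, so an algorithm need not look at it. Solutions of \eqref{RD} have no empty regions. They are strictly positive, and somewhere in any large box the noise amplifies a very small value to order one. Moreover, a change in $a$ shifts the noise in a single direction, whereas the noise in each cell has infinitely many degrees of freedom. To our knowledge, no sharpness theorem was known for a bistable stochastic PDE.

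Our proof has no algorithm and no differential inequality. We make the event $\{\psi(T,0)>\eta\}$ more likely by adding a drift $h$ to the noise, and we choose $h$ to be adapted to the \emph{reversed} filtration. Then $h(t,\cdot)$ is independent of the noise before time $t$. When the density is low, $h$ therefore acts mostly in places where the solution has been small for a long time. In such places the equation is nearly linear, so the effect of a small increase in $a$ has had time to accumulate, and it outweighs $h$. A maximum principle turns this into a pathwise inequality whose hypotheses refer only to the past. That is how we avoid the rare amplifying regions.

The drift is the one of F\"ollmer \cite{Fol}, with time reversed. Related ideas in percolation are the comparison of conditioned and sprinkled measures by Vanneuville \cite{Van} and the entropy bounds of Dewan and Muirhead \cite{DM}. As in \cite{Har}, we use the maximal solution restarted at a later time.

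We close the Introduction with notation. We write $\psi(t)$ for $x\mapsto\psi(t,x)$. The norm of $L^k(\P)$ is $\|\cdot\|_k$, and the norm of $L^2(\d t\,\d x)$ is $|\cdot|_2$. The heat kernel is $p_t(x)=(4\pi t)^{-1/2}\e^{-x^2/4t}$, and $\cP_t$ is its semigroup. The positive constants $c$ and $C$ change from line to line. They may depend on $V$, on $\lambda$, on the order of a moment, and on a compact interval that contains $a$. The letter $\Xi$ stands for a random variable that has all moments and is determined by the noise in the time interval under consideration.

\section{The Main Results}

\subsection{Hypotheses on the Reaction}

We write $V(u)=uf(u)$ and $V_a(u)=au+V(u)$, and we assume:
\begin{enumerate}
\item[\bf(F1)] $f\in C^1([0,\infty))$;
\item[\bf(F2)] for some $m\ge1$, the ratio $-uf'(u)/u^m$ stays between two positive constants as $u\to\infty$.
\end{enumerate}
It follows by integration that, for all $u\ge0$,
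\begin{equation}\label{f}
|f'(u)|\le C(1+u^{m-1}),\qquad uf'(u)\le C-cu^m,\qquad -C(1+u^m)\le f(u)\le C-cu^m .
\end{equation}
In particular, $V_a'$ is bounded above. Nothing is assumed about the sign changes or the concavity of $V$.

\subsection{Hypothesis on the Initial Profile}

Initial profiles belong to the set $\sC$ of continuous functions $\R\to[0,\infty)$ of at most polynomial growth. Invariant measures are probability measures on $\sC$. The point mass $\delta_0$ at the zero function is always invariant.

\subsection{The Main Results}

The first theorem is preparatory. The notion of solution is spelled out in \S3.2.

\begin{theorem}\label{th:exist}
For every $\psi(0)\in\sC$, equation \eqref{RD} has a unique solution, which is non-decreasing in $\psi(0)$ and in $a$. There is a solution $\Psi^a$ on $(0,\infty)\times\R$ that dominates all of these, and $\sup_{t\ge1}\|\Psi^a(t,0)\|_k<\infty$ for every $k$. As $t\to\infty$, the law of $\Psi^a(t)$ decreases stochastically to an invariant measure $\mu_+$, which is translation invariant and dominates every invariant measure. Either $\mu_+=\delta_0$, or $\mu_+$ is carried by strictly positive functions.
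\end{theorem}

Define the densities
\[
\rho(a,t):=\E\Psi^a(t,0),\qquad \rho(a):=\lim_{t\to\infty}\rho(a,t)=\int w(0)\,\mu_+(\d w).
\]
Our main result is the following.

\begin{theorem}\label{th:sharp}
For every $\lambda>0$ there is a real number $a_c=a_c(\lambda)$ with these properties.
\begin{enumerate}
\item If $a<a_c$, then $\delta_0$ is the only invariant measure. There are $c_a,C_a>0$ such that every solution satisfies
\[
\E\psi(t,x)\le C_a\e^{-c_at}\qquad\text{for all }t\ge1\text{ and }x\in\R.
\]
Almost surely, $\sup_{|x|\le\exp(c_at)}\psi(t,x)\le\e^{-c_at}$ for all large $t$.
\item If $a=a_c$, then $\rho(a,t)$ does not decay exponentially.
\item If $a>a_c$, then $\mu_+$ is carried by strictly positive functions, and every convex combination of $\delta_0$ and $\mu_+$ is invariant. Moreover,
\[
\rho(a)\ge c\,(a-a_c)^{800}\qquad\text{for }a_c<a\le a_c+1.
\]
\end{enumerate}
\end{theorem}

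We have made no attempt to optimize the exponent. To describe the critical curve, define the Maxwell point
\[
a_M:=\inf\Big\{a:\ \int_0^bV_a(u)\,\d u>0\text{ for some }b>0\Big\}.
\]

\begin{theorem}\label{th:curve}
The function $a_c$ is locally Lipschitz on $(0,\infty)$, and
\begin{equation}\label{bounds}
\frac{\lambda^4}{48}-\sup f\le a_c(\lambda)\le\frac{\lambda^4}{48}-f(0),\qquad\limsup_{\lambda\downarrow0}a_c(\lambda)\le a_M .
\end{equation}
\end{theorem}

\begin{remark}
The number $\lambda^4/48-f(0)$ is the stability threshold of the linearized equation. It equals $a_c$ when $f$ is maximal at zero. For \eqref{cubic} it exceeds $\vartheta$, whereas $a_M=\vartheta-\frac29(1+\vartheta)^2$. So for small $\lambda$ the transition of Theorem \ref{th:sharp} occurs where zero is linearly stable.
\end{remark}

The two theorems immediately give the noise-induced transition that was observed in \cite{ZTPS}.

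\begin{corollary}
Suppose $a>a_M$; for example, let $a=0$ and $\vartheta<1/2$ in \eqref{cubic}. Then part 3 of Theorem \ref{th:sharp} applies for all small $\lambda$, and part 1 applies for all large $\lambda$. One of the two applies to every $\lambda$ outside the compact set $\{\lambda:a_c(\lambda)=a\}$.
\end{corollary}

The following questions remain.

\begin{OP}
Is $\rho(a_c)=0$ for the cubic \eqref{cubic}? Is every invariant measure a mixture of $\delta_0$ and $\mu_+$? Is $a_c$ strictly increasing? The last question is the counterpart, in our setting, of the one asked in \cite{KKMS}.
\end{OP}

Theorem \ref{th:exist} is proved in \S3. Sections 4--6 contain the core of the argument, which shows that a small density decays faster than any power once $a$ is lowered. Section 7 improves this to exponential decay. Theorems \ref{th:sharp} and \ref{th:curve} are proved in \S8, and two general lemmas are left to the appendix.

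\section{Proof of Theorem \ref{th:exist}}

\subsection{The linear equation}

Let $Z(s,y;t,x)$ be the fundamental solution of $\partial_tZ=\partial_x^2Z+\lambda Z\dot W$, and put $\bar Z:=Z/p_{t-s}(x-y)$. We take the following facts from \cite{AJRS}; see also \cite{AKQ}.
\begin{enumerate}
\item[\bf(Z1)] Almost surely, $\bar Z$ is continuous and strictly positive, and $Z$ satisfies the Chapman--Kolmogorov equations. The kernel $Z(s,\cdot\,;t,\cdot)$ is a translation-covariant function of the noise in $(s,t)\times\R$. The law of $\bar Z(s,y;t,x)$ depends only on $t-s$ and has mean one.
\item[\bf(Z2)] On each bounded time interval, $\bar Z+1/\bar Z\le\Xi\,(1+|x|+|y|)^4$.
\item[\bf(Z3)] Almost surely, for all endpoints, there is a probability measure $\sP^{s,y}_{t,x}$ on continuous paths $\gamma$ from $(s,y)$ to $(t,x)$, under which $(\gamma_{r_1},\dots,\gamma_{r_n})$ has density $Z(s,y;r_1,z_1)\cdots Z(r_n,z_n;t,x)/Z(s,y;t,x)$.
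\end{enumerate}
Since $\E Z=p$, every non-random path functional $H\ge0$ satisfies
\begin{equation}\label{annealed}
\E\big[\bar Z(s,y;t,x)\,\sE^{s,y}_{t,x}H\big]=\text{the mean of $H$ under the Brownian bridge}.
\end{equation}
Cut $[s,t]$ into intervals of length at most one. Then $\bar Z$ is a Brownian bridge average of a product of independent factors, and Jensen's inequality gives
\begin{equation}\label{Zmom}
\|\bar Z(s,y;t,x)\|_k+\|1/\bar Z(s,y;t,x)\|_k\le\e^{C(1+t-s)}.
\end{equation}

Call a measurable function $g(t,x)$ \emph{admissible} if, on each bounded time interval, it is bounded above and $|g|$ is bounded by a polynomial in $x$. For such $g$ define
\[
Z^g(s,y;t,x):=Z(s,y;t,x)\,\sE^{s,y}_{t,x}\exp\Big(\int_s^tg(r,\gamma_r)\,\d r\Big),\qquad
Z^g_{s,t}w:=\int Z^g(s,y;t,\cdot)w(y)\,\d y .
\]
These kernels are positive, increase with $g$, and satisfy the Chapman--Kolmogorov equations. Differentiating the exponential along each path gives Duhamel's formula, in which all integrals converge by (Z2). Hence, for functions $w$ and $b$ of polynomial growth, the two identities
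\begin{equation}\label{FK}
w(t)=Z_{s,t}w(s)+\int_s^tZ_{r,t}(gw+b)(r)\,\d r,\qquad w(t)=Z^g_{s,t}w(s)+\int_s^tZ^g_{r,t}b(r)\,\d r
\end{equation}
are equivalent. We then say that $w$ has \emph{potential} $g$ and \emph{source} $b$. Finally, if $h$ is non-random, bounded and compactly supported, then
\begin{equation}\label{CM}
\text{the fundamental solution for the noise $\dot W+h$ is $Z^{\lambda h}$ a.s.,}
\end{equation}
because the two kernels solve the same It\^o equation.

\subsection{Comparison}

A \emph{solution} of \eqref{RD} is a continuous function $\psi\ge0$, of polynomial growth in $x$ locally uniformly in $t$, that has potential $a+f(\psi)$ and no source. By the stochastic Fubini theorem this is a mild solution in the sense of Walsh \cite{Wal}. A \emph{supersolution} may in addition have a non-negative source. We also allow $a$ to be a bounded measurable function of $(t,x)$.

\begin{lemma}\label{lem:comp}
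A supersolution that starts above a solution stays above it. Every element of $\sC$ is the initial profile of exactly one solution, and this solution satisfies $\psi(t)\le\e^{C(t-s)}Z_{s,t}\psi(s)$.
\end{lemma}

\begin{proof}
The difference of a supersolution and a solution has a non-negative source, and its potential is a difference quotient of $V_a$, which is admissible by \eqref{f}. So \eqref{FK} gives comparison and uniqueness. It also gives the upper bound, since $f$ is bounded above.

For existence, first replace $f$ by $f\vee(-n)$. The reaction is then Lipschitz, and Picard's iteration converges because the $j$-fold time-ordered convolution of $Z$ is $Z(t-s)^j/j!$. These solutions decrease in $n$, and their limit is a solution by dominated convergence.
\end{proof}

Lemma \ref{lem:comp} and (Z2) imply that every solution satisfies
\begin{equation}\label{box}
\sup_{[s+1,s+2]\times[0,1]}\psi\le\Xi\int\e^{-z^2/10}\psi(s,z)\,\d z,
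\end{equation}
where $\Xi$ is independent of the noise before time $s$. For an adapted solution that is stationary in $x$, the left side therefore has mean at most $C\,\E\psi(s,0)$.

\subsection{The maximal solution}

\begin{proof}[Proof of Theorem \ref{th:exist}]
As in \cite[\S4]{KKMS}, we compare with damped linear equations. By \eqref{f}, $V_a(u)\le Cb^{1+1/m}-bu$ for all $b\ge1$. We use this with $b=3/t$ for $0<t\le1$. The damping between times $r$ and $t$ is $(r/t)^3$, which erases the initial profile. Thus every solution satisfies
\[
\psi(t,x)\le C\int_0^t(r/t)^3r^{-1-1/m}(Z_{r,t}1)(x)\,\d r\le\Xi\,t^{-1/m}(1+|x|)^4\qquad(0<t\le1).
\]
Let $\Psi^a_s$ be the increasing limit, as $n\to\infty$, of the solutions that start from the constant $n$ at time $s$, and put $\Psi^a:=\Psi^a_0$. By dominated convergence, $\Psi^a_s$ is a solution on $(s,\infty)$. It dominates the solution started at time $s$ from any $w\in\sC$, as one sees by approximating $w$ with $w\wedge n$.

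It follows that $\Psi^a_s\le\Psi^a_{s'}$ for $s<s'$. Hence the law of $\Psi^a(t)$ decreases in $t$, and the moments are bounded for $t\ge1$. The decreasing limit $\Psi^a_{-\infty}$ is a solution for all times and is stationary in space and time. Its law $\mu_+$ at a fixed time is invariant and dominates every invariant measure.

The event $\{\Psi^a_{-\infty}(-1)\equiv0\}$ is invariant under spatial shifts of the noise, so it has probability zero or one. Off that event, $\Psi^a_{-\infty}(0)$ is strictly positive by \eqref{FK}.
\end{proof}

\section{Ancestral Lineages}

We need estimates that are uniform in time. The difficulty is that $\Psi^a(t)$ may be extremely small, and we have no good control on the slopes of its logarithm.

\subsection{Estimates that ignore the size of the solution}

Let $\phi_0$ be a strictly positive, stationary random element of $\sC$ that is independent of the noise after time $0$. Let $\phi$ be the solution of \eqref{RD} that starts from $\phi_0$, and put $\bar\phi(t):=Z_{0,t}\phi_0$. For $\ell\ge1$ and $n\ge1$ define
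\[
\bar\pi(r,y):=\frac{\bar\phi(r,y)Z(r,y;\ell,0)}{\bar\phi(\ell,0)},\qquad J_n:=\int_0^\ell\!\!\int\bar\pi\,\bar\phi^{\,n}\,\d y\,\d r .
\]

\begin{lemma}\label{lem:apriori}
For every $k\ge2$:
\begin{enumerate}
\item $\|J_n\|_k\le\e^{C\ell}\|\phi_0(0)^n\|_k$;
\item if $\ell=1$, then $\|\int_0^1\!\int\bar\pi^2\,\d y\,\d r\|_k\le C$;
\item $\bar\phi(\ell,0)\le\e^{C\ell}(1+J_m)\,\phi(\ell,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $\phi_0$. The ratio $\bar\phi(r,y)/\cP_r\phi_0(y)$ is a weighted average of values of $\bar Z$. By Jensen's inequality and \eqref{Zmom}, this ratio and its reciprocal have conditional $L^k$ norms at most $\e^{C\ell}$. By H\"older's inequality the same is true of $\bar\pi/b$, where
\[
b(r,y):=\frac{\cP_r\phi_0(y)\,p_{\ell-r}(y)}{\cP_\ell\phi_0(0)}=\int b_z(r,y)\,\nu(\d z).
\]
Here $b_z(r,\cdot)$ is the density at time $r$ of the Brownian bridge from $(0,z)$ to $(\ell,0)$, and $\nu$ is the probability measure proportional to $\phi_0(z)p_\ell(z)\,\d z$. When $\ell=1$ we have $\int b_z^2\,\d y=C(r(1-r))^{-1/2}$ for every $z$. Part 2 follows from this and the inequalities of Minkowski and Jensen.

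In the same way, the conditional $L^k$ norm of $J_n$ is at most $\e^{C\ell}\iint b\,\cP_r(\phi_0^n)$. Let $\cM$ be the centered Hardy--Littlewood maximal operator, which dominates every Gaussian average. Since $b_z(r,\cdot)$ is a Gaussian density with mean $z(1-r/\ell)$,
\[
\int_0^\ell\!\!\int b_z\,\cP_r(\phi_0^n)\,\d y\,\d r\le\int_0^\ell\cM(\phi_0^n)\big(z(1-r/\ell)\big)\,\d r\le2\ell\,\cM\cM(\phi_0^n)(0).
\]
This bound does not depend on $z$. Wiener's maximal inequality \cite{Wie} says that $\|\cM w(0)\|_k\le C\|w(0)\|_k$ for a stationary process $w$. Two applications of it prove part 1.

For part 3, let $\phi^\kappa$ be the solution that starts from $\kappa\phi_0$, where $0<\kappa\le1$. Then $\phi^\kappa\le\phi$ and $\phi^\kappa\le\kappa\e^{C\ell}\bar\phi$. Apply Jensen's inequality to the path average in $\phi^\kappa(\ell)=\kappa Z^{a+f(\phi^\kappa)}_{0,\ell}\phi_0$, and use \eqref{f}. The result is
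\[
\phi(\ell,0)\ge\kappa\,\bar\phi(\ell,0)\exp\big(-C\ell-\kappa\e^{C\ell}J_m\big).
\]
This holds for all $\kappa$ simultaneously. Take $\kappa=(1+\e^{C\ell}J_m)^{-1}$.
\end{proof}

Suppose $\phi_0$ is either the constant $1$ or $\Psi^a(s)$ with $s\ge1$. Parts 1 and 3 show that $\cP_\ell\phi_0(0)/\phi(\ell,0)$ has mean at most $\e^{C\ell}$. The first choice of $\phi_0$ shows that $\log\Psi^a(t,0)$ is integrable for $t\ge1$. The second gives
\begin{equation}\label{logbd}
\E\log\big[\cP_\ell\Psi^a(s)\big](0)\le C\ell+\E\log\Psi^a(s+\ell,0).
\end{equation}

\subsection{Lineages of the maximal solution}

For the rest of this section and in \S5, let $\phi:=\Psi^a$ and $g:=a+f(\phi)$. For $1\le r<t$ define
\[
\pi(t,x;r,y):=\frac{\phi(r,y)\,Z^g(r,y;t,x)}{\phi(t,x)} .
\]
This is the transition density of a Markov process $\gamma$ that runs backward in time from $(t,x)$, the \emph{lineage} of that point. Its law is
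\[
\sP_{t,x}(\d\gamma)=\frac1{\phi(t,x)}\int\phi(1,y)Z(1,y;t,x)\,\e^{\int_1^tg(r,\gamma_r)\d r}\,\sP^{1,y}_{t,x}(\d\gamma)\,\d y .
\]

\begin{lemma}\label{lem:disp}
If $\ell\ge1$, $t\ge\ell+1$ and $R\ge2$, then
\[
\P\Big\{\sP_{t,0}\Big(\sup_{[t-\ell,t]}|\gamma|>R\Big)>\tfrac12\Big\}\le\frac{C\ell}{R}.
\]
\end{lemma}

\begin{proof}
Let $X:=\sE_{t,0}\exp(\sup_{[t-\ell,t]}|\gamma|)\ge1$ and $\phi_0:=\phi(t-\ell)$. Since $g\le C$, identity \eqref{annealed} gives
\[
\E\big[\phi(t,0)X\mid\phi_0\big]\le\e^{C\ell}\int\phi_0(z)p_\ell(z)\e^{|z|}\,\d z\le\e^{C\ell}\,\cP_{2\ell}\phi_0(0).
\]
Take logarithms, and then use Jensen's inequality and \eqref{logbd}:
\[
\E\log X\le C\ell+\E\log\phi(t+\ell,0)-\E\log\phi(t,0)\le C\ell .
\]
The last step holds because the law of $\phi(t,0)$ decreases in $t$. On the event in the lemma we have $\log X\ge R-\log2$, so Markov's inequality finishes the proof.
\end{proof}

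\subsection{The margin}

Fix $\eps\in(0,1)$. By \eqref{f} we can choose $C_0$ so that $u\sup_{[0,u]}|f'|\le C_0(u+u^m)$ for all $u$. Define
\[
q:=\eps+C_0(\phi+\phi^m),
\]
and let $\pi^q$ be $\pi$ with $Z^{g-q}$ in place of $Z^g$. This is the transition density of the lineage killed at rate $q$. Set
\[
\cU v(t,x):=\int_1^t\!\!\int\pi^q(t,x;r,y)v(r,y)\,\d y\,\d r,\qquad N:=\cU(\eps/2).
\]
Since $q\ge\eps$, we have $0\le N\le1/2$. We call $N$ the \emph{margin}. We will see that lowering $a$ by $\eps$ lowers the solution by at least the fraction $N$. For $t\ge2$ define also
\[
\cO(t,x):=\Big(\int_{t-1}^t\!\int\pi(t,x;r,y)^2\,\d y\,\d r\Big)^{1/2},\qquad\omega:=\cO\vee\frac1N,\qquad\omega_*:=\omega^3\,\one_{\{\omega>\eps^{-1/20}\}} .
\]
These fields are stationary in $x$. \emph{Their values at time $t$ depend only on the noise before time $t$.}

\begin{proposition}\label{pr:margin}
There are $c_0,\eps_0>0$ such that the following holds. Suppose that
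\begin{equation}\label{H}
\eps\le\eps_0,\qquad S\ge3/\eps,\qquad\rho(a,S)\le\eps^{40}.
\end{equation}
Then, for all $t\ge2S$,
\[
\P\{N(t,0)<c_0\}\le C\eps^{14}\qquad\text{and}\qquad\E\,\omega_*(t,0)^2\le C\eps .
\]
\end{proposition}

\begin{proof}
We first show that, for all $t\ge2$ and $k\ge2$,
\begin{equation}\label{Omom}
\|\cO(t,0)\|_k+\|\eps/N(t,0)\|_k\le C.
\end{equation}
Apply Lemma \ref{lem:apriori} on the time interval $[t-1,t]$, with $\phi_0=\phi(t-1)$. On that interval $\phi\le C\bar\phi$ and $Z^g\le CZ$, so part 3 gives $\pi(t,0;\cdot,\cdot)\le C(1+J_m)\bar\pi$. Parts 1 and 2 now bound the moments of $\cO(t,0)$. They also bound those of
\[
A:=\sE_{t,0}\int_{t-1}^tq(r,\gamma_r)^2\,\d r\le C+C(1+J_m)J_{2m}.
\]
Let $\Delta:=1/(1+A)$. By the Cauchy--Schwarz inequality, $\sE_{t,0}\int_{t-\Delta}^tq\le\sqrt{\Delta A}\le1$. Jensen's inequality then gives $N(t,0)\ge\eps\Delta/(2\e)$, and \eqref{Omom} follows.

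Next assume \eqref{H} and $t\ge2S$. Put $\ell:=\lceil1/\eps\rceil$ and $R:=\eps^{-15}$, and note that $t-\ell-1\ge S$. By \eqref{box} and a union bound, $\phi\le\eps$ on $[t-\ell,t]\times[-R,R]$ outside an event of probability $C\ell R\eps^{39}\le C\eps^{23}$. By Lemma \ref{lem:disp}, outside an event of probability $C\eps^{14}$, the lineage of $(t,0)$ stays in this box with $\sP_{t,0}$-probability at least $1/2$. When both statements hold, $q\le C\eps$ in the box, and so
\[
N(t,0)\ge\tfrac14\eps\ell\,\e^{-C\eps\ell}\ge c_0 .
\]
This is the first claim. Together with \eqref{Omom} it gives $\P\{\omega>\eps^{-1/20}\}\le C\eps^{14}$ for small $\eps$, and $\E\omega^{12}\le C\eps^{-12}$. The second claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{A Domination Argument}

This section is deterministic. It says when a perturbation $h$ of the noise is outweighed by a decrease of $\eps$ in $a$. The condition involves $h(t,x)$ only in combination with the noise before time $t$, although the effect of $h(t,x)$ depends on the noise after time $t$.

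\begin{proposition}\label{pr:dom}
There is a constant $C_1$ such that the following holds almost surely. Let $h$ be any bounded, compactly supported, measurable function that vanishes for $t\le2$. Let $\chi$ solve \eqref{RD} from time $1$ on, with $a-\eps+\lambda h$ in place of $a$ and with $\chi(1)\le\phi(1)$. If
\begin{equation}\label{cond}
C_1\big(\eps^{-3/5}|h|_2+\eps^{-1/2}|h\,\omega_*|_2\big)\le1,
\end{equation}
then $\chi\le\phi$. If $h=0$, then $\chi\le(1-N)\phi$.
\end{proposition}

We use the classical domination principle, which is Lemma \ref{lem:maxp} in the appendix. Call $H\ge0$ \emph{supermedian} if $\int\pi^q(t,x;r,y)H(r,y)\,\d y\le H(t,x)$ for all $r<t$ and $x$. The principle says that if $\cU v\le H$ on $\{v>0\}$, then $\cU v\le H$ everywhere. Both $N$ and $\e^{-\eps t}$ are supermedian.

\begin{lemma}\label{lem:level}
Let $v\ge0$ be bounded and vanish for $t\le2$. If $\omega\le K$ on $\{v>0\}$, then
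\[
\cU v\le CK^2\eps^{-1/2}|v|_2\,N\qquad\text{everywhere.}
\]
\end{lemma}

\begin{proof}
Let $v_j$ be the restriction of $v$ to the times in $(j,j+1]$. If $v_j(t,x)>0$, then the Cauchy--Schwarz inequality gives
\[
\cU v_j(t,x)\le\cO(t,x)|v_j|_2\le K|v_j|_2\,\e^{-\eps(t-j-1)}.
\]
By the domination principle, the outer inequality holds everywhere. Also $\cU v_j=0$ for $t\le j$. Summing over $j<t$ and using Cauchy--Schwarz again, we get $\cU v\le CK\eps^{-1/2}|v|_2$. On $\{v>0\}$ we have $1\le KN$, so the asserted bound holds there. A second use of the domination principle extends it to all points.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:dom}]
Let $K_i:=2^i\eps^{-1/20}$. Split $|h|$ according to the sets $A_0:=\{\omega\le K_0\}$ and $A_i:=\{K_{i-1}<\omega\le K_i\}$, $i\ge1$. For $i\ge1$ we have $K_i^2|h\one_{A_i}|_2\le8K_i^{-1}|h\,\omega_*|_2$. So Lemma \ref{lem:level} yields
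\[
\lambda\,\cU|h|\le C_1\big(\eps^{-3/5}|h|_2+\eps^{-1/2}|h\,\omega_*|_2\big)N .
\]
Under \eqref{cond}, the function $n:=\cU(\eps/2-\lambda|h|)$ therefore takes values in $[0,1/2]$.

We claim that $\bar\chi:=(1-n)\phi$ is a supersolution of the equation for $\chi$. By the definition of $\cU$, the function $n\phi$ has potential $g-q$ and source $\phi\,(\eps/2-\lambda|h|)$. Hence $\bar\chi$ has potential $g$ and source $\phi\,(qn-\eps/2+\lambda|h|)$. Relative to the potential $a-\eps+\lambda h+f(\bar\chi)$, its source is $\phi$ times
\[
(1-n)\big[\eps+f(\phi)-f(\bar\chi)-\lambda h\big]+qn-\frac\eps2+\lambda|h| .
\]
This is non-negative, because $(1-n)\eps\ge\eps/2$ and $|f(\phi)-f(\bar\chi)|\le qn$. Since $\bar\chi(1)=\phi(1)$, Lemma \ref{lem:comp} gives $\chi\le(1-n)\phi$. Both assertions follow.
\end{proof}

\section{A Backward Girsanov Argument}

Define
\[
\theta(a,t,\eta):=\P\{\Psi^a(t,0)>\eta\},
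\]
which is non-decreasing in $a$ and non-increasing in $t$.

\subsection{One step}

The key estimate says that, at low density, lowering $a$ by $\eps$ lowers $\theta$ by a fraction much larger than $\eps$.

\begin{proposition}\label{pr:step}
Assume \eqref{H}, with $\eps_0$ small enough. Then, for every $\eta>0$:
\begin{enumerate}
\item If $T\ge2S$, then $\theta(a-\eps,T,(1-c_0)\eta)\le\theta(a,T,\eta)+C\eps^{14}$.
\item If $T\ge4S$ and $\theta(a-\eps,T,\eta)\le1/4$, then
\[
\big(1+\tfrac1{10}\eps^{9/10}\big)\,\theta(a-\eps,T,\eta)\le\theta(a,T-2S,\eta).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Part 1 follows from Proposition \ref{pr:margin} and the case $h=0$ of Proposition \ref{pr:dom}.

For part 2, let $F:=\{\Psi^{a-\eps}(T,0)>\eta\}$ and $\theta:=\P(F)$. We may assume that $\theta>0$. Let $\sG_r$ be generated by the noise in $[r,T]\times\R$. The event $F':=\{\Psi^{a-\eps}_{2S}(T,0)>\eta\}$ contains $F$ and belongs to $\sG_{2S}$, and $\P(F')\le\theta(a,T-2S,\eta)$. If $\P(F')\ge2\theta$, we are done. Otherwise, since $Y:=\P(F\mid\sG_{2S})$ vanishes off $F'$, we have $\theta^2\le2\theta\,\E Y^2$. Therefore
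\[
\Var Y\ge\theta/2-\theta^2\ge\theta/4 .
\]

Apply Lemma \ref{lem:tilt} with $\beta:=\eps^{9/10}$ and $\kappa:=\eps^{2/3}$, and note that $\beta^3\kappa^{-4}=\eps^{1/30}$. We obtain a measure $\Q$ and a backward-simple drift $h$, supported in times $[2S,T]$, such that $\dot B:=\dot W-h$ is a white noise under $\Q$ and
\begin{equation}\label{gain}
|h|_2\le\eps^{2/3},\qquad\E_\Q|h|_2^2\le3\beta^2\theta,\qquad\Q(F)\ge\big(1+\tfrac18\beta-C\eps^{1/30}\beta\big)\theta .
\end{equation}

Construct $Z$, $\phi=\Psi^a$ and $\omega_*$ from the noise $\dot B$. Let $\chi$ be $\Psi^{a-\eps}$ constructed from the noise $\dot W$, so that $F=\{\chi(T,0)>\eta\}$. The drift $h$ takes only finitely many values. We can therefore apply \eqref{CM} to each of them and conclude that the fundamental solution for $\dot W$ is $Z^{\lambda h}$. So $\chi$ solves the equation driven by $\dot B$, with $a-\eps+\lambda h$ in place of $a$. Also $\chi(1)\le\phi(1)$, because the two noises agree up to time $2S$.

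Under $\Q$, the variable $h(t,x)$ is independent of the restriction of $\dot B$ to times before $t$, and that restriction determines $\omega_*(t,x)$. Proposition \ref{pr:margin} thus gives
\[
\E_\Q|h\,\omega_*|_2^2=\int_{2S}^T\!\!\int\E_\Q\big[h(t,x)^2\big]\,\E_\Q\big[\omega_*(t,x)^2\big]\,\d x\,\d t\le C\eps\beta^2\theta .
\]
The first term in \eqref{cond} is at most $C_1\eps^{1/15}\le1/2$. By Markov's inequality, \eqref{cond} fails with $\Q$-probability at most $C\beta^2\theta$. When it holds, $\chi\le\phi$ by Proposition \ref{pr:dom}. Hence
\[
\Q(F)\le\Q\{\phi(T,0)>\eta\}+C\beta^2\theta=\theta(a,T,\eta)+C\beta^2\theta .
\]
For small $\eps$, this and \eqref{gain} give $(1+\beta/10)\theta\le\theta(a,T,\eta)\le\theta(a,T-2S,\eta)$.
\end{proof}

\subsection{Iteration}

\begin{proposition}\label{pr:fast}
For each compact interval $I$ there is $\eps_1>0$ with the following property. If $a\in I$, $\eps\le\eps_1$ and $\rho(a)<\eps^{40}$, then there is a finite $S$ such that
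\[
\rho\big(a-3\eps^{1/20},t\big)\le\exp\big(-(t/S)^{1/84}\big)\qquad\text{for all large }t .
\]
\end{proposition}

\begin{proof}
We first show that, for small $\eps$, condition \eqref{H} implies
\begin{equation}\label{boost}
\rho\big(a-2\eps^{1/20},S/\eps\big)\le\exp\big(-\eps^{-1/21}\big).
\end{equation}
By monotonicity, \eqref{H} remains true when $a$ is lowered. Let $J:=\lfloor\eps^{-19/20}\rfloor$ and $\eta:=(1-c_0)^J$. Apply part 1 of Proposition \ref{pr:step} $J$ times, starting from level $1$:
\[
\theta(a-J\eps,2S,\eta)\le\eps^{40}+CJ\eps^{14}\le\tfrac14 .
\]
We may now apply part 2 $J$ times, and we get
\[
\theta\big(a-2J\eps,\,2S(J+1),\,\eta\big)\le\big(1+\tfrac1{10}\eps^{9/10}\big)^{-J}\le\exp\big(-c\eps^{-1/20}\big).
\]
The second moments are bounded, so $\rho\le\eta+C\theta^{1/2}$. Since $J\eps\le\eps^{1/20}$ and $2(J+1)\le1/\eps$, this proves \eqref{boost}.

Now choose $S\ge3/\eps$ with $\rho(a,S)\le\eps^{40}$. Define
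\[
\delta_j:=\eps^{2^j},\qquad S_j:=S\eps/\delta_j,\qquad a_0:=a,\qquad a_{j+1}:=a_j-2\delta_j^{1/20}.
\]
Then $S_j\ge3/\delta_j$ and $S_{j+1}=S_j/\delta_j$. For small $\eps$ we also have $\exp(-\delta_j^{-1/21})\le\delta_{j+1}^{40}$ and $a_j\ge a-3\eps^{1/20}$ for all $j$. By induction and \eqref{boost}, every triple $(a_j,\delta_j,S_j)$ satisfies \eqref{H}, and
\[
\rho(a_{j+1},S_{j+1})\le\exp\big(-\delta_j^{-1/21}\big).
\]
If $S_{j+1}\le t\le S_{j+2}$, then $t/S\le\delta_j^{-4}$. The proposition follows.
\end{proof}

\section{Exponential Decay}

The next result uses a coarse-grained fractional moment, in the manner of \cite{CV}. Say that a function of $T$ is \emph{negligible} if it is $o(T^{-k})$ for every $k$.

\begin{proposition}\label{pr:exp}
Suppose that $\rho(a,T)$ is negligible. Then $\rho(a',\cdot)$ decays exponentially for every $a'<a$. If $\rho(a,\cdot)$ itself decays exponentially, then so does $\rho(a',\cdot)$ for some $a'>a$.
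\end{proposition}

\begin{proof}
\emph{Step 1: A finite-size criterion.} Let $\bar g:=a+f(0)+C(\Psi^a\wedge1)$, where $C$ is so large that $a+f(u)\le\bar g$ whenever $u\le\Psi^a$. Let $\Xi$ be the variable in \eqref{box} for $s=T$, taken to depend only on the noise in $[T,T+1]$, which suffices for the bound at time $T+1$. Define
\[
K_j:=\Xi\int\e^{-z^2/10}\int_j^{j+1}Z^{\bar g}(0,y;T,z)\,\d y\,\d z,\qquad K:=\sum_{j\in\Z}K_j .
\]
If $\delta\ge0$ and $\psi$ is a solution with parameter $a-\delta$, then $\psi\le\Psi^a$. Therefore
\[
\sup_{[0,1]}\psi(T+1)\le\e^{-\delta T}\sum_jK_j\sup_{[j,j+1]}\psi(0).
\]
The $K_j$ depend only on the noise in $[0,T+1]$. Apply the inequality to $\Psi^{a-\delta}$ on successive time intervals of length $T+1$, and take moments of order $p\in(0,1)$. By independence and stationarity, $\E\sup_{[0,1]}\Psi^{a-\delta}(t)^p$ decays exponentially along these times provided that
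\begin{equation}\label{crit}
\sum_j\E\big(\e^{-\delta T}K_j\big)^p<1 .
\end{equation}
The higher moments are bounded, so H\"older's inequality and monotonicity in $t$ then show that $\rho(a-\delta,\cdot)$ decays exponentially.

\emph{Step 2: A bound on $K$.} We claim that, outside an event of negligible probability,
\begin{equation}\label{Kbd}
K\le\e^{3T^{2/3}}\Big(\sup_{|z|\le T^2}\Psi^a(T,z)+\e^{-T^2}\Big).
\end{equation}
Let $\varphi$ be the solution with parameter $a$ that starts from the constant $\exp(-T^{2/3})$. Then $\E\varphi(t,0)\le\exp(Ct-T^{2/3})$ and $\varphi\le\Psi^a$. So $\sup_{t\le T}\E\varphi(t,0)$ is negligible: use the first bound for $t\le\sqrt T$ and the second afterwards. By \eqref{box}, and by (Z2) for $t\le1$, outside an event of negligible probability
\[
\varphi\le1/T\ \text{ on }[0,T]\times[-T^2,T^2],\qquad\Psi^a\le1/T\ \text{ on }[\sqrt T,T]\times[-T^2,T^2].
\]
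In that case every path that stays in $[-T^2,T^2]$ satisfies $\int_0^T\bar g\le\int_0^T(a+f(\varphi))+C\sqrt T$. Such paths contribute at most $\exp(C\sqrt T+T^{2/3})\,\varphi(T,z)$ to $(Z^{\bar g}_{0,T}1)(z)$. By \eqref{annealed}, the contribution of all other paths to $K$ has mean at most $\exp(CT-cT^3)$. Since $\P\{\Xi>\e^{\sqrt T}\}$ is negligible, \eqref{Kbd} follows.

\emph{Step 3: Conclusion.} For the first assertion, fix $\delta>0$ and put $K_j':=\e^{-\delta T}K_j$. For the second, choose $\delta>0$ with $\rho(a,t)=O(\e^{-2\delta t})$ and put $K_j':=K_j$. In both cases, \eqref{Kbd} and \eqref{box} show that $K':=\sum_jK'_j$ is at most $\e^{-\delta T/2}$ outside an event of negligible probability.

Take $p:=6\log T/(\delta T)$. Since $\E K_j\le\exp(CT-cj^2/T)$, Jensen's inequality gives
\[
\E(K'_j)^p\le T^{C/\delta}\e^{-j^2/T^2}\qquad\text{and}\qquad\E(K')^{2p}\le T^{C/\delta}
\]
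for large $T$. The terms with $|j|>T^2$ thus have a sum that tends to zero. The remaining terms sum to at most
\[
3T^2\,\E(K')^p\le3T^2\Big(T^{-3}+T^{C/\delta}\,\P\{K'>\e^{-\delta T/2}\}^{1/2}\Big),
\]
which also tends to zero. So $\sum_j\E(K_j')^p<1$ for some $T$. By \eqref{crit}, this proves the first assertion.

For the second, we have shown that $\sum_j\E K_j^p<1$. This inequality persists for $a'$ slightly larger than $a$, by dominated convergence, once we know that $\Psi^{a'}\downarrow\Psi^a$ as $a'\downarrow a$. The decreasing limit is a solution on $(0,\infty)$, so it lies between $\Psi^a$ and $\Psi^a_s$ for every $s>0$. It equals $\Psi^a$ because $\E\Psi^a_s(t,x)=\rho(a,t-s)\to\rho(a,t)$ as $s\downarrow0$. Now apply \eqref{crit} at $a'$, with $\delta=0$.
\end{proof}

\section{Proofs of Theorems \ref{th:sharp} and \ref{th:curve}}

Define $a_c:=\sup\{a:\rho(a)=0\}$. We start with the bounds which show that it is finite. They use two known facts about the linear equation, namely
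\begin{equation}\label{lyap}
\frac{\log\bar Z(0,0;\ell,0)}{\ell}\to-\frac{\lambda^4}{48}\ \text{ in probability},\qquad
\frac{\log\E\,(Z_{0,\ell}1)(0)^p}{\ell}\to\frac{\lambda^4}{48}(p^3-p)\quad(p>0)
\end{equation}
as $\ell\to\infty$. They are due to \cite{ACQ} and \cite{GL} respectively, and are stated here in our normalization. By \eqref{Zmom}, the first limit also holds in mean.

\begin{proof}[Proof of the two-sided bound in \eqref{bounds}]
For $p\in(0,1)$, Jensen's inequality conditionally on the noise after time $1$ gives
\[
\E\Psi^a(1+\ell,0)^p\le\e^{p(a+\sup f)\ell}\,\rho(a,1)^p\,\E\,(Z_{0,\ell}1)(0)^p .
\]
If $a+\sup f<\lambda^4/48$ and $p$ is small, the right side tends to zero by \eqref{lyap}. Then $\rho(a)=0$.

Conversely, suppose that $\rho(a)=0$. Use the notation of Lemma \ref{lem:apriori} with $\phi_0=\Psi^a(t)$. Jensen's inequality for the path average gives
\[
\log\phi(\ell,0)\ge\log\bar\phi(\ell,0)+(a+f(0))\ell-\e^{C\ell}(J_1+J_m).
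\]
We have $\E\log\phi(\ell,0)\le\E\log\phi_0(0)$ by monotonicity in time. By Jensen's inequality again, $\E\log\bar\phi(\ell,0)\ge\E\log\phi_0(0)+\E\log\bar Z(0,0;\ell,0)$. Part 1 of the lemma shows that $\E(J_1+J_m)\to0$ as $t\to\infty$. Therefore
\[
(a+f(0))\ell+\E\log\bar Z(0,0;\ell,0)\le0 .
\]
Divide by $\ell$ and let $\ell\to\infty$ to obtain $a\le\lambda^4/48-f(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Let $a<a_c$, and choose $a<a'<a''<a_c$. Then $\rho(a'')=0$, so $\rho(a',T)$ is negligible by Proposition \ref{pr:fast}. By Proposition \ref{pr:exp}, $\rho(a,\cdot)$ decays exponentially. Every solution lies below $\Psi^a$, and this gives the bound on the mean and the uniqueness of $\delta_0$. The almost sure bound follows from \eqref{box} and the Borel--Cantelli lemma, after $c_a$ is decreased. This proves part 1.

If $\rho(a_c,\cdot)$ decayed exponentially, then Proposition \ref{pr:exp} would give $\rho(a')=0$ for some $a'>a_c$. This proves part 2.

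Let $a>a_c$. Then $\rho(a)>0$, so $\mu_+$ is carried by strictly positive functions by Theorem \ref{th:exist}. If also $a\le a_c+1$, put $\eps:=\eps_1\wedge((a-a_c)/4)^{20}$. Then $a-3\eps^{1/20}>a_c$, and Proposition \ref{pr:fast} forces $\rho(a)\ge\eps^{40}$. This proves part 3.
\end{proof}

\begin{proof}[Proof of the rest of Theorem \ref{th:curve}]
\emph{Continuity.} If $\psi$ solves \eqref{RD}, then $b^{-1}\psi(r^4t,r^2x)$ solves it for another white noise, with $(\lambda,a,f)$ replaced by $(r\lambda,r^4a,r^4f(b\,\cdot))$. Let $\delta:=|r-1|$ and $b:=\e^{A\delta}$, where $A\delta\le1$. By \eqref{f},
\[
r^4f(bu)-f(u)\le A\delta(C-cu^m)+C\delta(1+u^m).
\]
For a large fixed $A$ and small $\delta$, this is at most $C\delta$. Comparison gives $a_c(r\lambda)\le r^4a_c(\lambda)+C|r-1|$ for $r$ on either side of $1$. Since $a_c$ is locally bounded, it is locally Lipschitz.

\emph{Small noise.} Let $a>a_M$ and $G(u):=\int_0^uV_a$. Choose a regular value of $G$ in $(0,\max G)$, and let $b$ be the first point at which it is attained. Then $V_a(b)>0$, and $G<G(b)$ on $[0,b)$. The even solution of $\varphi''=-V_a(\varphi)$ with $\varphi(0)=b$ satisfies $(\varphi')^2=2(G(b)-G(\varphi))$. It therefore decreases to zero at two finite points $\pm L$. Extended by zero, it is a stationary subsolution of the noiseless equation, as in \cite{AW}.

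Let $w^\lambda$ solve \eqref{RD} on $[-L-1,L+1]$, with zero boundary values and initial profile $\varphi$. It depends only on the noise over that interval. It lies below every solution on the line that starts above $\varphi$, because its kernel retains only the paths that stay in the interval.

By the strong maximum principle, $w^0(1)>\varphi$ on $(-L-1,L+1)$. So there is $d\in(0,1/2)$ such that $w^0(1)>\varphi(\cdot\pm d)$ on $[-L-\frac12,L+\frac12]$. The usual moment estimates for stochastic convolutions \cite{Wal} show that $w^\lambda(1)\to w^0(1)$ uniformly, in probability, as $\lambda\downarrow0$. Hence the event
\[
\{w^\lambda(1)\ge\varphi(\cdot+d)\vee\varphi(\cdot-d)\}
\]
has probability tending to one.

For integers $n\ge0$ and $j$ with $n+j$ even, call $(n,j)$ open if this event occurs for the noise shifted by $(n,jd)$. These events have a finite range of dependence that does not depend on $\lambda$. If $\Psi^a(n)\ge\varphi(\cdot-jd)$ and $(n,j)$ is open, then $\Psi^a(n+1)\ge\varphi(\cdot-(j\pm1)d)$. For small $\lambda$, the open sites dominate a supercritical oriented percolation \cite{LSS}. Thus $\inf_n\P\{\Psi^a(2n,0)\ge b\}>0$. It follows that $\rho(a)>0$, and so $a_c(\lambda)\le a$.
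\end{proof}

\appendix
\section{Appendix: Two General Lemmas}

\subsection{The domination principle}

\begin{lemma}\label{lem:maxp}
Let $v\ge0$ be bounded and measurable, and let $H$ be supermedian. If $\cU v\le H$ on $\{v>0\}$, then $\cU v\le H$ everywhere.
\end{lemma}

\begin{proof}
Run the killed lineage backward from $(t,x)$, and let all functions vanish once it has been killed or has passed time $1$. Observe it at the rings of an independent Poisson clock of rate $n$. Let $\tau$ be the first ring at which $v(\tau,\gamma_\tau)>0$, with $\tau:=1$ if there is none. By the Markov property of the observed chain,
\[
\cU v(t,x)=\sE\int_\tau^tv(r,\gamma_r)\,\d r+\sE\big[\cU v(\tau,\gamma_\tau);\,\tau>1\big].
\]
The mean time spent in $\{v>0\}$ before that ring is at most $1/n$, so the first term is at most $n^{-1}\sup v$. The second is at most $\sE[H(\tau,\gamma_\tau);\tau>1]$, which is at most $H(t,x)$ by optional stopping. Let $n\to\infty$.
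\end{proof}

\subsection{A drift adapted to the future}

Fix $0<S<T$, and let $\sG_r$ be generated by the noise in $[r,T]\times\R$. Call a random function $h$ \emph{backward-simple} if:
\begin{itemize}
\item it is equal to one of finitely many bounded, compactly supported functions that vanish for times outside $[S,T]$; and
\item for some $S=r_0<\dots<r_n=T$, its restriction to each $(r_{i-1},r_i]\times\R$ is $\sG_{r_i}$-measurable.
\end{itemize}

\begin{lemma}\label{lem:tilt}
Let $F\in\sG_0$, $\theta:=\P(F)>0$ and $Y:=\P(F\mid\sG_S)$, and let $\beta,\kappa\in(0,1)$. There are a backward-simple $h$ and a probability measure $\Q$, equivalent to $\P$, with the following properties. Under $\Q$, the field $\dot B:=\dot W-h$ is a white noise whose restriction to times before $r$ is independent of $\sG_r$, for every $r$. Moreover, for a universal constant $C$,
\[
|h|_2\le\kappa,\qquad\E_\Q|h|_2^2\le3\beta^2\theta,\qquad\Q(F)\ge\theta+\tfrac12\beta\Var Y-C\beta^4\kappa^{-4}\theta .
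\]
\end{lemma}

\begin{proof}
All stochastic calculus in this proof is in the filtration $(\sG_r)$, with $r$ decreasing. By the martingale representation theorem,
\[
Y_r:=\E(Y\mid\sG_r)=\theta+\int_{(r,T)\times\R}\zeta\,\d W,
\]
where $\zeta$ is predictable and vanishes before time $S$. Since $0\le Y\le1$, we have $\E|\zeta|_2^2\le\theta$. The Burkholder--Davis--Gundy inequality gives $\E|\zeta|_2^4\le C\,\E|Y-\theta|^4\le C\theta$.

Let $\Q_1$ have density $(1+\beta Y)/(1+\beta\theta)$, which is at most $2$. Then
\[
\Q_1(F)=\theta+\frac{\beta\Var Y}{1+\beta\theta}\ge\theta+\tfrac12\beta\Var Y .
\]
The density process of $\Q_1$ is the stochastic exponential of $\int h_1\,\d W$, where $h_1:=\beta\zeta/(1+\beta Y_r)$ satisfies $|h_1|\le\beta|\zeta|$.

Let $h_2$ be $h_1$, switched off when its accumulated $L^2$ norm reaches $\kappa/2$. Let $\Q_2$ be the corresponding measure, whose density is also at most $2$. The two measures agree on $\{|h_1|_2<\kappa/2\}$, and the complement of this event has $\Q_1$-probability at most $C\beta^4\kappa^{-4}\theta$. Thus
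\[
\Q_2(F)\ge\theta+\tfrac12\beta\Var Y-C\beta^4\kappa^{-4}\theta,\qquad\E_{\Q_2}|h_2|_2^2\le2\beta^2\theta .
\]

Finally, approximate $h_2$ in $L^2(\P\otimes\d t\,\d x)$ by backward-simple functions $h$. We can arrange that $|h|_2\le\kappa$ by switching $h$ off at the first step that would violate this bound. The stochastic exponentials converge in probability and have mean one, so the corresponding measures $\Q$ converge to $\Q_2$ in total variation. A close enough approximation satisfies the stated bounds, with a larger $C$. The assertion about $\dot B$ is Girsanov's theorem.
\end{proof}

\end{document}
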